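\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\re}{\mathbb{R}}
\newcommand{\co}{\mathbb{C}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\z}{\bar z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[The identity theorem for pseudoholomorphic curves]{The sharp
modulus of continuity in the identity theorem for pseudoholomorphic
curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32Q65, 35B60; 35R45, 58E20}

\begin{document}

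\begin{abstract}
We determine exactly which moduli of continuity of an almost complex
structure force every non-constant pseudoholomorphic curve to have
discrete fibers and finite order of vanishing. They include all
H\"older moduli, which answers questions of Rosay and of Ivashkovich
and Shevchishin, and all moduli $o(1/\sqrt{\ln(1/s)})$. For each
excluded modulus, including $1/\sqrt{\ln(1/s)}$, there is a smooth,
non-constant curve in $\re^4$ which is constant on a disk. We also find
the sharp condition for unique continuation of energy minimizing maps
into continuous Riemannian metrics.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the zeros of solutions $u:\Omega\to\co^n$, on an
open set $\Omega\subseteq\co$, of the nonlinear Cauchy-Riemann
inequality
\begin{equation}\label{CR}
 \left|\frac{\partial u}{\partial\z}\right|\le
 \omega(|u|)\left|\frac{\partial u}{\partial z}\right|.
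\end{equation}
If an almost complex structure $J$ has modulus of continuity $\omega$,
then, up to constants, a $J$-holomorphic curve satisfies (\ref{CR}) in
coordinates centered at any of its values. So (\ref{CR}) governs the
identity theorem: the statement that a non-constant curve takes each
value on a discrete set, and with finite order.

The identity theorem is known for Lipschitz $J$ (see \cite{is}). Rosay
\cite{rosay} proved that for $J\in\cc^{0,1/2}$, a curve which is
constant on an open set is constant. He asked whether this holds for
every H\"older exponent, and whether the open set can be replaced by a
zero of infinite order or a non-isolated zero. The problem of zeros in
H\"older structures goes back to Ivashkovich and Shevchishin
(\cite{is}; see \cite{rosay} Remark 3). For $J$ merely continuous,
Rosay found a curve in $\co^4$ with a non-isolated zero, and Coffman,
Pan, and Zhang \cite{cpz} found a differentiable curve in $\co^2$ which
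is not $\cc^1$.

Our main result, Theorem \ref{thmJ}, is that the identity theorem holds
for all structures with modulus $O(\omega)$ if and only if
\begin{equation}\label{U}
 \liminf_{\rho\to0^+}\ \frac1{\ln\ln(1/\rho)}
 \int_\rho^1\frac{\omega(s)^2}{s}\,ds=0.
\end{equation}
This condition holds for all H\"older and Dini moduli, so the answers
to Rosay's questions above are affirmative. It holds whenever
$\omega(s)\sqrt{\ln(1/s)}\to0$, and it fails if
$\omega(s)=1/\sqrt{\ln(1/s)}$ near $0$.

Section \ref{sec2} proves unique continuation under condition
(\ref{U}), for a class of maps in any dimension which includes the
solutions of (\ref{CR}) (Theorem \ref{thmmain}). Section \ref{sec3}
constructs a counterexample for every $\omega$ violating (\ref{U}).

Section \ref{sec4} combines these to prove Theorem \ref{thmJ}, and
shows that every non-constant curve in a H\"older structure is a
branched immersion (Theorem \ref{thmbranch}). In Section \ref{sec5}, we
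treat energy minimizing maps into a Riemannian metric with modulus
$\sigma$. There the necessary and sufficient condition is (\ref{U})
with $\sigma$ in place of $\omega^2$.

\section{Nonlinear Cauchy-Riemann inequalities}\label{sec2}

\begin{notation}
A \emph{modulus} is a continuous, weakly increasing function
$\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$. For $\rho>0$, let
$$I(\rho)=\int_\rho^1\omega(s)^2\,\frac{ds}s.$$
If $\omega$ satisfies (\ref{U}), then so does $C\omega(Cs)$. The
letters $c$, $C$ denote positive constants which may change from line
to line.
\end{notation}

\begin{notation}
Let $\Omega\subseteq\re^d$ be open, $d\ge2$, and let
$u:\Omega\to\re^n$ be in $\cc^0\cap W^{1,2}_{loc}$. For an open ball
$B\Subset\Omega$, the \emph{harmonic replacement} of $u$ is the map
$h:B\to\re^n$ with $\Delta h=0$ and $u-h\in W^{1,2}_0(B)$. Define
$$\eta(u,B)=\frac{\|\nabla(u-h)\|_{L^2(B)}}{\|\nabla u\|_{L^2(B)}},$$
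with $\eta(u,B)=0$ if $u$ is constant on $B$. By orthogonality,
\begin{equation}\label{pyth}
 \int_B|\nabla h|^2=(1-\eta(u,B)^2)\int_B|\nabla u|^2.
\end{equation}
Once a center has been chosen and moved to the origin, $B_r$ denotes
the ball $B(0,r)$, and
\begin{align*}
 M(r)&=\max_{|x|\le r}|u(x)|,&E(r)&=\int_{B_r}|\nabla u|^2,\\
 H(r)&=\int_{S^{d-1}}|u(r\theta)|^2d\theta,&
 N(r)&=\frac{E(r)}{r^{d-2}H(r)}.
\end{align*}
\end{notation}

\subsection{Comparison with the harmonic replacement}

\

The following estimates come from the standard iteration of Morrey and
Campanato (\cite{g} Chapter III), which we recall briefly.

\begin{prop}\label{propreg}
Suppose $B_{2R}\Subset\Omega$, and $\eta(u,B)\le2^{-d}$ for all balls
$B\subseteq B_{2R}$.
\begin{itemize}
\item[(a)] For $x,y\in\overline{B_R}$,
$$|u(x)-u(y)|\le C_d\left(|x-y|/R\right)^{1/2}
\left(R^{2-d}E(2R)\right)^{1/2}.$$
\item[(b)] If also $R=1$, $0<a\le1$, and $\eta(u,B)\le A\rho^a$ for all
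balls $B\subseteq B_2$, where $\rho$ is the radius of $B$, then
$\|\nabla u\|_{\cc^{0,a/2}(\overline{B_1})}\le C_{d,a,A}E(2)^{1/2}$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\tau B$ be the concentric ball scaled by $\tau<1$, let
$\eta=\eta(u,B)$, and let
$D(B)=\min_\xi\int_B|\nabla u-\xi|^2$, over constant matrices $\xi$.
The interior estimates for $h$ give
\begin{align*}
\int_{\tau B}|\nabla u|^2&\le2(\tau^d+\eta^2)\int_B|\nabla u|^2,\\
D(\tau B)&\le C\tau^{d+2}D(B)+C\eta^2\int_B|\nabla u|^2.
\end{align*}
Iterating the first inequality with $\tau=1/4$ gives
$\int_{B(x,\rho)}|\nabla u|^2\le C(\rho/R)^{d-1}E(2R)$, and Morrey's
lemma gives (a). In case (b), iterating it with a smaller $\tau$, from
a small fixed radius, gives the bound $C\rho^{d-a}E(2)$. The second
inequality then iterates to $D(B(x,\rho))\le C\rho^{d+a}E(2)$, and
Campanato's criterion gives (b).
\end{proof}

The next Lemma limits how fast the frequency $N(r)$ can grow as $r$
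decreases. It is important that the error is quadratic in $\eta$.

\begin{lem}\label{lemmono}
Suppose $B_R\Subset\Omega$, $0<r_0<R$, $E(r_0)>0$, and
$\eta(u,B_r)\le\frac12$ for $r_0\le r\le R$. Then $\ln N$ is absolutely
continuous on $[r_0,R]$, and almost everywhere,
$$(\ln N)'(r)\ge-2\,\eta(u,B_r)^2\,(\ln E)'(r).$$
\end{lem}
\begin{proof}
If $H(r)=0$, then the harmonic replacement on $B_r$ is zero, and
$\eta(u,B_r)=1$. So $E$ and $H$ are both positive on $[r_0,R]$, and
they are absolutely continuous there. Let
$$A_1=\int_{S^{d-1}}|r\partial_ru(r\theta)|^2d\theta,\qquad
A_2=\int_{S^{d-1}}|\nabla_\theta(u(r\theta))|^2d\theta.$$
For almost every $r$, the restriction of $u$ to $\partial B_r$ is in
$W^{1,2}$, and
$$rE'=r^{d-2}(A_1+A_2),\qquad rH'\le2\sqrt{A_1H}.$$
For $\kappa>0$, the map $(|x|/r)^\kappa u(rx/|x|)$ agrees with $u$ on
$\partial B_r$, and its Dirichlet integral on $B_r$ is
$r^{d-2}(\kappa^2H+A_2)/(2\kappa+d-2)$. By Dirichlet's principle and
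(\ref{pyth}), with $\eta=\eta(u,B_r)$,
$$(2\kappa+d-2)(1-\eta^2)E\le r^{d-2}(\kappa^2H+A_2).$$
By continuity, this also holds for $\kappa=0$. The choice
$\kappa=\sqrt{A_1/H}$ makes the RHS equal to $rE'$, and satisfies
$2\kappa\ge rH'/H$. Therefore
\begin{equation}\label{mono}
 (1-\eta^2)\left(\ln(r^{d-2}H)\right)'\le(\ln E)'.
\end{equation}
It follows that $(\ln N)'\ge-\frac{\eta^2}{1-\eta^2}(\ln E)'$, and
$E'\ge0$.
\end{proof}

The second Lemma uses the fact that harmonic polynomials have integer
degree. We will need its smallness condition in explicit form.

\begin{lem}\label{lemgap}
Let $\nu>0$ and $0<\delta,\tau\le1$, with
$\dist(\nu,\{d,d+2,d+4,\ldots\})\ge\delta$. Suppose $B_r\Subset\Omega$
and
$$8e^{2\nu\tau}\eta(u,B_r)\le\delta^2\tau^2.$$
If $E(e^{-\tau}r)\ge e^{-\nu\tau}E(r)$, then
$E(e^{-2\tau}r)\ge e^{-\nu\tau}E(e^{-\tau}r)$.
\end{lem}
\begin{proof}
Let $h$ be the harmonic replacement on $B_r$, and
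$\eta=\eta(u,B_r)$. Expanding $h$ in homogeneous harmonic polynomials
gives, for $\rho\le r$,
\begin{equation}\label{series}
 E_h(\rho)=\int_{B_\rho}|\nabla h|^2=\sum_{k\ge1}a_k\rho^{2k+d-2},
 \qquad a_k\ge0.
\end{equation}
For $j=0,1,2$, let $x_j=e^{j\nu\tau}E(e^{-j\tau}r)$, and define $y_j$
in the same way from $E_h$. Applying $2\cosh t\ge2+t^2$ to each term of
(\ref{series}) gives $y_0+y_2\ge(2+\delta^2\tau^2)y_1$. Also,
$y_0\le x_0$, and $|E(\rho)-E_h(\rho)|\le2\eta E(r)$ for $\rho\le r$,
so $|x_j-y_j|\le2e^{2\nu\tau}\eta x_0$. Hence
\begin{align*}
x_2&\ge(2+\delta^2\tau^2)x_1-x_0-8e^{2\nu\tau}\eta x_0\\
&\ge x_1+(1+\delta^2\tau^2)(x_1-x_0),
\end{align*}
and $x_1\ge x_0$ implies $x_2\ge x_1$.
\end{proof}

\begin{rem}
For $\eta=0$, (\ref{mono}) is Almgren's monotonicity formula
\cite{almgren}, which was applied to unique continuation by Garofalo
and Lin \cite{gl}. Deriving monotonicity from a homogeneous competitor,
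without an equation, is a device familiar from the work of Weiss
\cite{weiss}. Lemma \ref{lemgap} is a three-annulus lemma of the type
used by Simon \cite{simon}. The idea that the smallness of a solution
of a nonlinear equation restrains its frequency has a precedent in
Kukavica's work on backward uniqueness \cite{k}.
\end{rem}

\subsection{Finite order of vanishing}

\

At a zero of infinite order, Lemma \ref{lemmono} gives an upper bound
for $N$ and Lemma \ref{lemgap} gives a lower bound, both in terms of
$M(r)$ instead of $r$. Condition (\ref{U}) makes these bounds
incompatible.

\begin{thm}\label{thmmain}
Let $\omega$ be a modulus satisfying {\rm(\ref{U})}, and let
$\Omega\subseteq\re^d$ be open and connected. Suppose
$u:\Omega\to\re^n$ is in $\cc^0\cap W^{1,2}_{loc}$, $u\not\equiv0$, and
for every ball $B\Subset\Omega$,
\begin{equation}\label{hyp}
 \eta(u,B)\le\omega\Big(\sup_B|u|\Big).
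\end{equation}
Then, with any zero of $u$ as the origin, there is an integer $m\ge1$
such that $M(r)=r^{m+o(1)}$ as $r\to0$. More precisely, every sequence
of radii $r\to0$ has a subsequence along which the maps
$$u^r(x)=\frac{u(rx)}{(r^{2-d}E(r))^{1/2}}$$
converge, locally uniformly and in $W^{1,2}_{loc}(\re^d)$, to a
non-zero homogeneous harmonic polynomial map of degree $m$.
\end{thm}
\begin{proof}
The first three steps prove the following statement.
\begin{itemize}
\item[$(*)$] If $u(0)=0$, $B_{2R}\Subset\Omega$,
$\omega(M(2R))\le2^{-d}$, and $E(r)=O(r^k)$ as $r\to0$ for every $k$,
then $u\equiv0$ on $B_R$.
\end{itemize}
Assume these hypotheses, and suppose toward a contradiction that
$M(R)>0$. Because $u(0)=0$, we have $E(r)>0$ exactly when $M(r)>0$.

\smallskip
\noindent\emph{Step 1: an upper bound for $N$.}
By Proposition \ref{propreg}(a), $u$ is H\"older continuous on
$\overline{B_R}$, with exponent $\frac12$ and some constant $L$. Let
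$r\le R$ with $M=M(r)>0$, and let $\rho=(M/(4L))^2$. Since
$M\le L\sqrt r$, we have $\rho\le r/16$. On $B_\rho$, $|u|\le M/4$.
Near a point of $\overline{B_r}$ where $|u|=M$, there is a ball of
radius $\rho/2$, contained in $B_r$, on which $|u|\ge3M/4$. The
Poincar\'e inequality on $B_r$ gives $M^2\rho^d\le CR^2E(r)$. So there
is a constant $\Lambda$ such that
$$M(r)\le(\Lambda E(r))^\gamma\quad\text{for }0<r\le R,
\qquad\gamma=\frac1{2d+2}.$$
By (\ref{hyp}) and Lemma \ref{lemmono},
$(\ln N)'\ge-2\omega((\Lambda E)^\gamma)^2E'/E$ where $E>0$.
Integrating from $r$ to $R$, with the substitution
$s=(\Lambda E)^\gamma$, gives
\begin{equation}\label{upper}
 \ln N(r)\le C+\frac2\gamma I\big((\Lambda E(r))^\gamma\big)
 \le C+\frac2\gamma I(M(r))
\end{equation}
for all $r\le R$ with $M(r)>0$.

\smallskip
\noindent\emph{Step 2: a lower bound for $N$.}
Fix such an $r$, and suppose $\nu$ is an integer with
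\begin{equation}\label{nu}
 \nu\ge2d,\qquad\nu-d\text{ odd},\qquad60\,\nu^2\omega(M(r))\le1.
\end{equation}
Since $8e^2<60$, Lemma \ref{lemgap} applies with $\delta=1$ and
$\tau=1/\nu$, at every radius $r'\le r$. If $E(r')>0$ and
$E(e^{-\tau}r')\ge e^{-1}E(r')$, then by induction,
$$E(e^{-j\tau}r')\ge(e^{-j\tau})^\nu E(r')\quad\text{for all }j,$$
which contradicts the vanishing of $E$ to infinite order. So
$E(e^{-\tau}r')\le e^{-1}E(r')$ for all $r'\le r$. In particular, the
radii $r_j=e^{-j/\nu}r$ satisfy $E(r_j)\le e^{-j}E(r)$. They also
satisfy $r_{j+1}^{2-d}\le e^{(j+1)/2}r^{2-d}$, because $\nu\ge2d$. With
$A_1$ as in the Proof of Lemma \ref{lemmono},
\begin{align*}
\left|\sqrt{H(r_j)}-\sqrt{H(r_{j+1})}\right|
&\le\int_{r_{j+1}}^{r_j}\sqrt{A_1(\rho)}\,\frac{d\rho}\rho
\le\left(\frac{r_{j+1}^{2-d}E(r_j)}\nu\right)^{1/2}\\
&\le e^{(1-j)/4}\left(\frac{r^{2-d}E(r)}\nu\right)^{1/2}.
\end{align*}
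Now $H(r_j)\to0$ and $\sum_{j\ge0}e^{(1-j)/4}<6$, so summing over $j$
gives $N(r)\ge\nu/36$. This excludes $\omega(M(r))=0$, since $N(r)$ is
finite. When $M(r)$ is small enough, the largest $\nu$ satisfying
(\ref{nu}) is at least $c\,\omega(M(r))^{-1/2}$. Thus
\begin{equation}\label{lower}
 \omega(M(r))^2N(r)^4\ge c
\end{equation}
whenever $M(r)$ is positive and sufficiently small.

\smallskip
\noindent\emph{Step 3: comparing the bounds.}
$M$ is continuous, with $M(0)=0<M(R)$, so it takes every sufficiently
small value $\rho>0$. For $a=8/\gamma$, (\ref{upper}) and (\ref{lower})
give
$$-\rho\frac d{d\rho}e^{aI(\rho)}=a\,\omega(\rho)^2e^{aI(\rho)}\ge c.$$
Integrating, $e^{aI(\rho)}\ge c\ln(1/\rho)$ for all small $\rho$. The
lower limit in (\ref{U}) is then at least $1/a$. This contradiction
proves $(*)$.

\smallskip
\noindent\emph{Step 4: the zero set has no interior.}
Let $Z$ be the interior of $u^{-1}(0)$, and let $x\in\Omega$ be in its
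closure. Then $u(x)=0$, so there is a ball $B(x,3R)\Subset\Omega$ on
which $\omega(|u|)\le2^{-d}$. Applying $(*)$ with center
$x'\in Z\cap B(x,R)$ shows that $u\equiv0$ on $B(x',R)$, so $x\in Z$.
Since $\Omega$ is connected and $u\not\equiv0$, $Z$ is empty.

\smallskip
\noindent\emph{Step 5: rescaling.}
Take any zero as the origin, fix a small $R$, and now let
$r_j=e^{-j}R$. By Step 4, the numbers $\nu_j=\ln(E(r_j)/E(r_{j+1}))\ge0$
are defined, and by $(*)$ they do not tend to $\infty$. For each
$\nu>0$ outside $\{d,d+2,\ldots\}$, Lemma \ref{lemgap} with $\tau=1$
shows that $\nu_j\le\nu$ implies $\nu_{j+1}\le\nu$, for all large $j$.
No such $\nu$ can lie strictly between $\liminf\nu_j$ and
$\limsup\nu_j$, so $\nu_j$ has a finite limit $\nu_\infty$.

For each integer $l$, the Dirichlet integral of $u^{r_j}$ on $B_{e^l}$
tends to $e^{l\nu_\infty}$. By Proposition \ref{propreg}(a), a
subsequence of $u^{r_j}$ converges locally uniformly to a map $P$ with
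$P(0)=0$. On each fixed ball, the difference between $u^{r_j}$ and its
harmonic replacement tends to $0$ in $W^{1,2}$, by (\ref{hyp}). So $P$
is harmonic, the convergence is strong in $W^{1,2}_{loc}$, and
$\int_{B_\rho}|\nabla P|^2=\rho^{\nu_\infty}$ for $\rho=e^l$. In the
expansion (\ref{series}) for $P$, letting $l\to\pm\infty$ shows that
$a_k=0$ unless $2k+d-2=\nu_\infty$. Thus $P$ is non-zero and
homogeneous, of the degree $m\ge1$ determined by $2m+d-2=\nu_\infty$.

Every small $r$ is within a factor $e$ of some $r_j$, so the same
conclusion holds for any sequence $r\to0$. It follows that $M(r)$ is
comparable to $(r^{2-d}E(r))^{1/2}$, which is $r^{m+o(1)}$.
\end{proof}

For H\"older moduli, there is an expansion of the kind proved by
Hartman and Wintner \cite{hw} for linear differential inequalities.

\begin{cor}\label{corholder}
Let $\Omega\subseteq\re^d$ be open and connected, and $0<\alpha\le1$.
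Suppose $u\in\cc^0\cap W^{1,2}_{loc}$ is non-constant, and
$\eta(u,B)\le A(\osc_Bu)^\alpha$ for all balls $B\Subset\Omega$. Then
$u\in\cc^1(\Omega)$, and for each $x_0\in\Omega$ there is a non-zero
homogeneous harmonic polynomial map $P$, of some degree $m\ge1$, with
\begin{equation}\label{expansion}
\begin{split}
u(x_0+x)&=u(x_0)+P(x)+o(|x|^m),\\
\nabla u(x_0+x)&=\nabla P(x)+o(|x|^{m-1}).
\end{split}
\end{equation}
If $d=2$, the zeros of $\nabla u$ are isolated.
\end{cor}
\begin{proof}
We may assume $x_0=0$ and $u(0)=0$. Theorem \ref{thmmain} applies with
$\omega(s)=A(2s)^\alpha$, and gives $m$. By Proposition
\ref{propreg}(a), $\eta(u,B)\le C\rho^{\alpha/2}$ for balls $B$ of
radius $\rho$ near $0$. For small $r$, the maps $u^r$ inherit this
estimate on $B_2$, where their Dirichlet integrals are bounded. By
Proposition \ref{propreg}(b), they are bounded in
$\cc^{1,\alpha/4}(\overline{B_1})$. In particular, $u$ is $\cc^1$ near
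$0$.

Give the space of homogeneous harmonic polynomial maps of degree $m$
the norm $\|P\|=\|\nabla P\|_{L^2(B_1)}$. Let $\Pi_r$ be the orthogonal
projection onto this space for the Dirichlet product on $B_r$, and let
$P_r=\Pi_ru$. By Theorem \ref{thmmain},
\begin{equation}\label{proj}
\|\nabla(u-P_r)\|_{L^2(B_r)}=o(E(r)^{1/2}),\qquad
\frac{r^{m+d/2-1}\|P_r\|}{E(r)^{1/2}}\to1.
\end{equation}
If $h$ is the harmonic replacement on $B_r$ and $r/2\le r'\le r$, then
$\Pi_rh=\Pi_{r'}h$, both being the part of $h$ of degree $m$. Hence
$$\|P_r-P_{r'}\|\le\|\Pi_r(u-h)\|+\|\Pi_{r'}(u-h)\|
\le Cr^{\alpha/2}\|P_r\|.$$
These relative errors are summable over dyadic radii, so $P_r$ has a
non-zero limit $P$. By (\ref{proj}), the maps $r^{-m}u(rx)$ are bounded
multiples of $u^r$, and their gradients converge to $\nabla P$ in
$L^2(B_1)$. So they converge to $P$ in $\cc^1(\overline{B_1})$, which
is (\ref{expansion}). For $d=2$, some component of $P$ is
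$\operatorname{Re}(bz^m)$ with $b\ne0$, so
$|\nabla P(x)|\ge c|x|^{m-1}$.
\end{proof}

\begin{cor}\label{corCR}
Let $\omega$ be a modulus satisfying {\rm(\ref{U})}, and let
$\Omega\subseteq\co$ be open and connected. Suppose $u:\Omega\to\co^n$
is in $\cc^0\cap W^{1,2}_{loc}$, $u\not\equiv0$, and {\rm(\ref{CR})}
holds almost everywhere. Then each zero $z_0$ of $u$ is isolated, and
there is an integer $m\ge1$ with $|u(z)|=|z-z_0|^{m+o(1)}$ as
$z\to z_0$.
\end{cor}
\begin{proof}
For a disk $B$, $f\in W^{1,2}(B)$, and $\varphi\in W_0^{1,2}(B)$,
integration by parts gives
$\int_B\langle\nabla f,\nabla\varphi\rangle
=4\int_B\langle f_{\z},\varphi_{\z}\rangle$, in the real inner
products. Use this with $\varphi=u-h$, first for $f=u$ and then for
$f=\varphi$:
$$\|\nabla\varphi\|_{L^2}^2=\int_B\langle\nabla u,\nabla\varphi\rangle
\le4\|u_{\z}\|_{L^2}\|\varphi_{\z}\|_{L^2}
=2\|u_{\z}\|_{L^2}\|\nabla\varphi\|_{L^2}.$$
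Since $|u_z|\le|\nabla u|$, this shows that for any constant $\kappa$,
\begin{equation}\label{etaCR}
 |u_{\z}|\le\kappa|u_z|\text{ a.e.\ on }B\quad\implies\quad
 \eta(u,B)\le2\kappa.
\end{equation}
So Theorem \ref{thmmain} applies with the modulus $2\omega$. Let
$z_0=0$. By (\ref{CR}), $\partial u^r/\partial\z\to0$ in $L^2_{loc}$,
so every limit of the maps $u^r$ is holomorphic, and equal to $vz^m$
for some $v\in\co^n\setminus\{0\}$. Therefore $|u^r|$ is bounded above
and below on the unit circle, uniformly for small $r$, and $|u(z)|$ is
comparable to $M(|z|)$.
\end{proof}

\begin{rem}
When $\omega(s)=Cs$ and $u$ is $\cc^1$, (\ref{CR}) gives
$|u_{\z}|\le C|u|$ locally, and the zeros are isolated by the
similarity principle (\cite{fhs}; see \cite{cpz} Corollary 2.8 for a
scalar version under weak differentiability assumptions). In Corollary
\ref{corCR}, it matters that the ratio $|u_{\z}|/|u_z|$ is small in
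terms of $|u|$. Coffman and Pan \cite{cp} constructed a smooth map to
$\co^2$ with an isolated zero of infinite order, at which this ratio
vanishes to infinite order in $z$.
\end{rem}

\begin{rem}
Testing with $u-h$ shows that (\ref{hyp}) holds for weak solutions of
$\Delta u=\operatorname{div}F$ with $|F|\le\omega(|u|)|\nabla u|$. So
Theorem \ref{thmmain} also gives strong unique continuation, in every
dimension, for continuous solutions of systems
$\operatorname{div}(A(u)\nabla u)=0$ with $A(0)=\Id$ and $A$ H\"older
continuous.
\end{rem}

\section{Examples at and beyond the threshold}\label{sec3}

Throughout this Section, $\omega$ is a modulus for which (\ref{U})
fails. We construct a map to $\co^2$ which passes from a monomial in
one coordinate to a monomial of higher degree in the other, infinitely
many times. This alternating scheme is that of \cite{rosay} and
\cite{cp}, and it is in the tradition of the counterexample of Pli\'s
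\cite{plis}. Here the degrees grow fast enough for the map to reach $0$
at a positive radius, and the coefficient of the resulting equation is
a function of $u$ alone, with the prescribed modulus.

\begin{lem}\label{lemseq}
For each $a>0$ there is a constant $C_a$ such that
\begin{equation}\label{slow}
 s^a\le C_a\,\omega(s)\quad\text{for }0\le s\le1.
\end{equation}
Further, given $0<\eps_*\le1$, there exist a constant $K$, numbers
$1=t_0<t_1<\cdots\to\infty$, and positive integers $m_j$, so that, with
$$\eps(t)=\min\{\eps_*,K\omega(e^{-20t})\},\qquad
\eps_j=\frac1{t_{j+1}-t_j},$$
we have $\eps_j=\eps(t_{j+1})$ and
\begin{equation}\label{mj}
 m_j\le m_{j+1}\le(1+2\eps_j)m_j,\qquad m_j\ge t_{j+1}^2,\qquad
 \ln m_{j+1}=o(t_j).
\end{equation}
\end{lem}
\begin{proof}
There is some $\delta>0$ with $I(\rho)\ge\delta\ln\ln(1/\rho)$ for all
small $\rho$. For such $\rho$, define $\rho'<\rho$ by
$\delta\ln\ln(1/\rho')=I(\rho)+1$. Then
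$$1\le I(\rho')-I(\rho)\le\omega(\rho)^2\ln(1/\rho')
=\omega(\rho)^2e^{(I(\rho)+1)/\delta}.$$
Since $I(\rho)=o(\ln(1/\rho))$, (\ref{slow}) follows.

Let $K^2=160/\delta$. The function $\eps(t)$ is continuous, positive,
and weakly decreasing to $0$, and for $t\ge1$,
\begin{equation}\label{diverge}
 \int_0^t\eps^2=\frac{K^2}{20}I(e^{-20t})+O(1)\ge8\ln t-C.
\end{equation}
Let $t_{j+1}$ be the smallest $t>t_j$ with $(t-t_j)\eps(t)=1$. It
exists, since otherwise $\eps^2$ would be integrable at $\infty$, and
$t_{j+1}-t_j\ge1$. For $j\ge1$ and $t_j<t\le t_{j+1}$, we have
$\eps(t)\le\min\{\eps_{j-1},1/(t-t_j)\}$, so
$\int_{t_j}^{t_{j+1}}\eps^2\le2\eps_{j-1}$. Also,
$\int_{t_j}^{t_{j+1}}\eps^2\ge\eps_j$ for all $j$. By (\ref{diverge}),
the sums $S_j=\sum_{k<j}\eps_k$ therefore satisfy
$$4\ln t_{j+1}-C\le S_j\le\int_0^{t_j}\eps^2=o(t_j).$$

Define $m_{j+1}=\lceil(1+\eps_j)m_j\rceil$. Then
$m_j\ge m_0e^{S_j/2}\ge t_{j+1}^2$ for all $j$, if the integer $m_0$ is
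chosen large enough. This implies $\eps_jm_j\ge1$, so
$m_{j+1}\le(1+2\eps_j)m_j$, and $m_{j+1}\le3m_0e^{2S_j}$.
\end{proof}

\begin{lem}\label{lemmod}
Let $\sigma$ be either $\omega$ or $\omega^2$, and let $G$ be a matrix
valued function on a ball with center $0$ and radius at most $\frac12$.
Suppose $|G(w)|\le C\sigma(|w|^{16})$, and
$$|G(w)-G(w')|\le C|w-w'|^{1/4}\quad\text{whenever }
|w-w'|\le|w|^{16}.$$
Then $|G(w)-G(w')|\le C'\sigma(|w-w'|)$ for all $w$, $w'$.
\end{lem}
\begin{proof}
Assume $|w'|\le|w|$. If $|w-w'|\le|w|^{16}$, use (\ref{slow}).
Otherwise, $|G(w)|+|G(w')|\le2C\sigma(|w|^{16})\le2C\sigma(|w-w'|)$.
\end{proof}

\begin{example}\label{exu}
We construct a $\cc^\infty$ map $u:\co\to\co^2$ whose zero set is the
closed unit disk, and a compactly supported function ${\bf Q}$ on
$\co^2$, with values in the complex symmetric $2\times2$ matrices, such
that
\begin{equation}\label{beltrami}
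 u_{\z}={\bf Q}(u)\overline{u_z},
\end{equation}
\begin{equation}\label{Qprop}
 {\bf Q}(0)=0,\qquad\|{\bf Q}\|\le\tfrac12,\qquad
 \|{\bf Q}(w)-{\bf Q}(w')\|\le C\omega(|w-w'|).
\end{equation}
In particular, $u$ satisfies (\ref{CR}) with the modulus $C\omega$.

Fix smooth functions $b_\pm:[0,1]\to[0,1]$ with $b_+^4+b_-^4=1$,
$b_+\equiv0$ near $0$, and $b_-\equiv0$ near $1$. Apply Lemma
\ref{lemseq} with a small $\eps_*$, which will depend only on $b_\pm$.
Define smooth functions $\beta_j$ on $\re$, $j\ge0$, as follows. For
$t_j\le t\le t_{j+1}$,
$$\beta_j(t)=b_-(\eps_j(t-t_j)),\qquad
\beta_{j+1}(t)=b_+(\eps_j(t-t_j)),$$
and all the others vanish. For $t\le1$, $\beta_0=1$ and all the others
vanish. Let ${\bf e}_j=(1,0)$ for even $j$ and ${\bf e}_j=(0,1)$ for
odd $j$, and define
$$\mu(t)=\sum_jm_j\beta_j(t)^4,\qquad
W(t,\theta)=e^{-t}\sum_j\beta_j(t)^2e^{im_j\theta}{\bf e}_j.$$
Then $|W|=e^{-t}$. On $[t_j,t_{j+1}]$ we have $m_j\le\mu\le m_{j+1}$,
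so by (\ref{mj}), $\mu(t)\ge t^2$, and
\begin{equation}\label{small}
 |\beta_k'|+\left|1-\frac{m_k}\mu\right|\le C_0\eps_j\le C_0\eps(t)
 \qquad(k=j,j+1),
\end{equation}
where $C_0$ depends only on $b_\pm$. Also by (\ref{mj}), for each
$l\ge0$, as $t\to\infty$,
\begin{equation}\label{derivs}
 |\mu^{(l)}(t)|\le e^{o(t)},\qquad|D^lW(t,\theta)|\le e^{-t+o(t)}.
\end{equation}

For $z=e^{s+i\theta}$ with $s>0$, define $t\in\re$ and $u(z)$ by
$$s=\int_t^\infty\frac{d\tau}{\mu(\tau)},\qquad u(z)=W(t,\theta),$$
and let $u(z)=0$ for $|z|\le1$. The integral converges because
$\mu(t)\ge t^2$ for $t\ge1$, and $t\to\infty$ as $s\to0^+$. Since
$\partial_s=-\mu\,\partial_t$, (\ref{derivs}) shows that $u$ and all of
its derivatives tend to $0$ as $|z|\to1^+$. So $u$ is smooth on $\co$.

Next, we express the derivatives of $u$ in terms of its values. Let
$\Psi(\zeta)=\zeta/\sqrt{|\zeta|}$, with $\Psi(0)=0$; this function is
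H\"older continuous on $\co$ with exponent $\frac12$. Let
$$a_j^\pm=\pm\left(1-\frac{m_j}\mu\right)\beta_j-2\beta_j'.$$
For $w\in\co^2\setminus\{0\}$, let $t=-\ln|w|$, let $w^{(j)}$ be the
coordinate of $w$ along ${\bf e}_j$, and define the column vectors
\begin{align*}
p(w)&=\sum_ja_j^+(t)\,\Psi\big(w^{(j)}/|w|\big)\,{\bf e}_j,\\
q(w)&=\frac{2w}{|w|}+\sum_ja_j^-(t)\,\Psi\big(w^{(j)}/|w|\big)\,{\bf e}_j.
\end{align*}
If $w=W(t,\theta)$ and $\beta_j(t)\ne0$, then
$\Psi(w^{(j)}/|w|)=\beta_j(t)e^{im_j\theta}$. If $\beta_j(t)=0$, then
$a_j^\pm(t)=0$. From
$$u_s=\mu e^{-t}\sum_j(\beta_j^2-2\beta_j\beta_j')e^{im_j\theta}{\bf e}_j,
\qquad iu_\theta=-e^{-t}\sum_jm_j\beta_j^2e^{im_j\theta}{\bf e}_j,$$
we get, for $|z|>1$,
\begin{equation}\label{pq}
\begin{split}
2\z u_{\z}&=u_s+iu_\theta=\mu e^{-t}p(u),\\
2zu_z&=u_s-iu_\theta=\mu e^{-t}q(u).
\end{split}
\end{equation}

The vectors $p$ and $q-2w/|w|$ vanish for $|w|\ge1/e$. Elsewhere, by
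(\ref{small}), they have length at most $4C_0\eps(t)$. Take
$\eps_*\le1/(24C_0)$, so that $|p|\le\frac16$ and $1\le|q|\le3$. Define
${\bf Q}(0)=0$, and for $w\ne0$,
$${\bf Q}=\frac{pq^T+qp^T}{|q|^2}-\frac{(p^T\bar q)\,qq^T}{|q|^4}.$$
This matrix is symmetric and satisfies ${\bf Q}\bar q=p$, so (\ref{pq})
implies (\ref{beltrami}). Its norm is at most $3|p|\le\frac12$, and
$\|{\bf Q}(w)\|\le C\omega(|w|^{20})$. The functions $a_j^\pm$ and
their first derivatives are bounded uniformly in $j$, so
$$\|{\bf Q}(w)-{\bf Q}(w')\|\le C\left(|w-w'|/|w|\right)^{1/2}
\quad\text{for }|w-w'|\le|w|/2.$$
Lemma \ref{lemmod} now gives the last estimate in (\ref{Qprop}) on the
ball $|w|\le\frac12$. It extends to $\co^2$ because ${\bf Q}(w)=0$ for
$|w|\ge1/e$.
\end{example}

\begin{rem}
The constant $C$ in (\ref{Qprop}) cannot always be made small. Step 3
in the Proof of Theorem \ref{thmmain} only needs the lower limit in
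(\ref{U}) to be less than $1/(16(d+1))$. So Corollary \ref{corCR} is
also valid for sufficiently small multiples of $1/\sqrt{\ln(1/s)}$,
while Example \ref{exu} shows that it fails for large multiples.
\end{rem}

\section{Applications to pseudoholomorphic curves}\label{sec4}

\begin{notation}
A tensor field on a smooth manifold $X$ is of class $\cc^{0,\omega}$ if
every point has a chart in which its components $G$ satisfy
$|G(w)-G(w')|\le C\omega(|w-w'|)$. For a continuous almost complex
structure $J$ on $X$ and a Riemann surface $S$, a map $u:S\to X$ is
\emph{$J$-holomorphic} if it is in $\cc^0\cap W^{1,2}_{loc}$ and
$u_y=J(u)u_x$ almost everywhere, in holomorphic coordinates $z=x+iy$.
On $\co^n$, $J_0$ is multiplication by $i$, and
$\Theta(\xi,\xi')=\langle J_0\xi,\xi'\rangle$ is the standard
symplectic form. A structure $J$ is \emph{compatible} with $\Theta$ if
$\Theta(\cdot,J\cdot)$ is symmetric and positive definite.
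\end{notation}

For a $J$-holomorphic map to $\co^n$, we have
$2u_{\z}=J_0(J(u)-J_0)u_x$ and $u_x=u_z+u_{\z}$. So, at almost every
point where $\|J(u)-J_0\|\le1$,
\begin{equation}\label{Jineq}
 |u_{\z}|\le\|J(u)-J_0\|\,|u_z|.
\end{equation}

\begin{thm}\label{thmJ}
For a modulus $\omega$, the following are equivalent.
\begin{itemize}
\item[(a)] $\omega$ satisfies {\rm(\ref{U})}.
\item[(b)] For every almost complex manifold $(X,J)$ with
$J\in\cc^{0,\omega}$, every non-constant $J$-holomorphic map $u$ from a
connected Riemann surface to $X$ has discrete fibers, and at each point
$z_0$ there is an integer $m\ge1$ such that, in local coordinates,
$$|u(z)-u(z_0)|=|z-z_0|^{m+o(1)}.$$
\item[(c)] For every $J\in\cc^{0,\omega}$ on $\co^2$ which is
compatible with $\Theta$ and equal to $J_0$ outside a compact set,
every $\cc^\infty$ $J$-holomorphic map $\co\to\co^2$ which is constant
on a disk is constant.
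\end{itemize}
\end{thm}
\begin{proof}
Assume (a), let $u$ be as in (b), and fix a point $w_0\in X$. After an
affine change of coordinates in a chart, $w_0=0$ and
$\|J(w)-J_0\|\le C\omega(C|w|)$. By (\ref{Jineq}), Corollary
\ref{corCR} applies on a small disk around any $z_0\in u^{-1}(w_0)$,
unless $u\equiv w_0$ on that disk. So $z_0$ is either an interior point
of the fiber, or an isolated point at which the estimate in (b) holds.
The interior of the fiber is therefore closed, and it is empty because
$u$ is non-constant. This proves (b), and (b) clearly implies (c).

Now suppose (a) fails, and let $u$ and ${\bf Q}$ be as in Example
\ref{exu}. The real linear map $L(w):\xi\mapsto{\bf Q}(w)\bar\xi$
anticommutes with $J_0$, has norm at most $\frac12$, and is
self-adjoint because ${\bf Q}$ is symmetric. Define
$$J=(\Id-L)^{-1}J_0(\Id-L)=J_0(\Id+L)^{-1}(\Id-L).$$
The first expression shows that $J^2=-\Id$. The second shows that
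$$\Theta(\xi,J\xi')=\langle\xi,(\Id+L)^{-1}(\Id-L)\xi'\rangle$$
is symmetric and positive definite. By (\ref{Qprop}),
$J\in\cc^{0,\omega}$, and $J=J_0$ outside the support of ${\bf Q}$.
Equation (\ref{beltrami}) reads $u_x+J_0u_y=L(u)(u_x-J_0u_y)$, which
rearranges to $u_y=J(u)u_x$. So $u$ is a smooth, non-constant
$J$-holomorphic map vanishing on the unit disk, and (c) fails.
\end{proof}

\begin{thm}\label{thmbranch}
Let $J$ be an almost complex structure on $X$ which is locally H\"older
continuous, with any exponent $0<\alpha\le1$, and let $u$ be a
non-constant $J$-holomorphic map from a connected Riemann surface to
$X$. In coordinates centered at any point and at its image, with
$J(0)=J_0$, there are an integer $m\ge1$ and a vector $v\ne0$ so that
$$u(z)=vz^m+o(|z|^m),\qquad du=mvz^{m-1}dz+o(|z|^{m-1}).$$
In particular, $u$ is a $\cc^1$ immersion outside a discrete set.
\end{thm}
\begin{proof}
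Work on a small disk around $0$. By Theorem \ref{thmJ}, $u$ is
non-constant there. For a smaller disk $B$ with center $z_1$, let
$T=\frac12(\Id-J_0J(u(z_1)))$. Then $TJ(u(z_1))=J_0T$ and
$\|T-\Id\|\le\frac12$. On $B$, the map $Tu$ satisfies
$(Tu)_y=TJ(u)T^{-1}(Tu)_x$, and
$$\|TJ(u)T^{-1}-J_0\|\le C(\osc_Bu)^\alpha\le1.$$
Harmonic replacement commutes with $T$, so (\ref{Jineq}) and
(\ref{etaCR}) give
$$\eta(u,B)\le3\eta(Tu,B)\le C(\osc_Bu)^\alpha.$$
Corollary \ref{corholder} applies, and the polynomial $P$ in
(\ref{expansion}) is holomorphic by (\ref{Jineq}).
\end{proof}

\begin{rem}
For Lipschitz $J$, Theorem \ref{thmbranch} is known (see \cite{is}).
The other form of the identity theorem, which compares two non-constant
curves, does fail in H\"older structures: two different curves can agree
on an open set (\cite{is}, \cite{rosay}). The $\cc^1$ conclusion in
Theorem \ref{thmbranch} is classical, and \cite{cpz} Example 5.3 shows
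that it does not extend to all continuous $J$.
\end{rem}

\section{An application to minimal surfaces}\label{sec5}

Let $g$ be a continuous Riemannian metric on a manifold $X$, and let
$\Omega\subseteq\re^d$ be open, $d\ge2$. By a \emph{minimizer} we mean a
map $u:\Omega\to X$ in $\cc^0\cap W^{1,2}_{loc}$ which, on every ball
$B$ in some neighborhood of each point, minimizes $\int_B|du|_g^2$
among continuous $W^{1,2}$ maps with the same boundary values. When $g$
is not differentiable, the harmonic map equation is not available, but
Theorem \ref{thmmain} does not require an equation.

\begin{thm}\label{thmg}
For a modulus $\sigma$, the following are equivalent.
\begin{itemize}
\item[(a)] $\omega=\sqrt\sigma$ satisfies {\rm(\ref{U})}.
\item[(b)] For every $(X,g)$ with $g\in\cc^{0,\sigma}$, every
non-constant minimizer $u$ on a connected open set
$\Omega\subseteq\re^d$, and every $x_0\in\Omega$, there is an integer
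$m\ge1$ such that, in local coordinates,
$$\sup_{B(x_0,r)}|u-u(x_0)|=r^{m+o(1)}.$$
\end{itemize}
If $g$ is locally H\"older continuous, then every such $u$ is $\cc^1$
and has an expansion {\rm(\ref{expansion})} at every point. If, further,
$d=2$ and $u$ is weakly conformal, then $u$ is an immersion outside a
discrete set.
\end{thm}
\begin{proof}
Work in a convex chart, and suppose $\|g-\Id\|\le\kappa<1$ on the
convex hull of $u(\overline B)$. The harmonic replacement $h$ takes
values in this hull, so minimality gives
$(1-\kappa)\int_B|\nabla u|^2\le(1+\kappa)\int_B|\nabla h|^2$. By
(\ref{pyth}),
\begin{equation}\label{etag}
 \eta(u,B)^2\le2\kappa.
\end{equation}

Assume (a), and fix $w_0\in X$. Choose coordinates with $w_0=0$ and
$\|g(w)-\Id\|\le C\sigma(C|w|)$. By (\ref{etag}), (\ref{hyp}) holds with
the modulus $C\omega(Cs)$ on a small ball around each point of
$u^{-1}(w_0)$. By Theorem \ref{thmmain}, either $u\equiv w_0$ on that
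ball, or all the zeros in it have finite integer order. So the interior
of $u^{-1}(w_0)$ is closed, hence empty, and (b) follows.

If $g$ is H\"older continuous with exponent $\alpha$, then for a small
ball $B$ with center $x_1$, apply (\ref{etag}) after the linear change
of coordinates $g(u(x_1))^{1/2}$. These matrices and their inverses are
locally bounded, so $\eta(u,B)\le C(\osc_Bu)^{\alpha/2}$, and Corollary
\ref{corholder} applies. A weakly conformal $\cc^1$ map is an immersion
wherever $du\ne0$.

It remains to show that (b) fails if (a) does. This is done in Example
\ref{exg}.
\end{proof}

\begin{rem}
The last assertion applies to Morrey's solutions of the Plateau problem
\cite{morrey}, and shows that their interior branch points are isolated
for any H\"older continuous metric. For general metric space targets,
minimal disks can collapse a continuum to a point (\cite{lw}), even if
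the isoperimetric constant is arbitrarily close to the Euclidean one
(\cite{cr}). In the following Example, such a collapse occurs in a
continuous, conformally Euclidean Riemannian metric.
\end{rem}

\begin{example}\label{exg}
Suppose $\omega=\sqrt\sigma$ does not satisfy (\ref{U}). We construct a
metric $g\in\cc^{0,\sigma}$ on a small ball $X\subseteq\co^3$ centered
at $0$, and a non-constant map $v$ from a disk to $X$, which vanishes on
a smaller disk and minimizes both energy and area for its boundary
values. Minimality is proved by a calibration argument. The radius of
$X$ is decreased as needed.

\smallskip
\noindent\emph{The surface.}
With $W$, $\mu$, $\eps$ as in Example \ref{exu}, let
$$U(t,\theta)=\big(W(t,\theta),e^{-2t+i\theta}\big),$$
and let $\Sigma$ be the image of $U$. The vectors $U_t$, $U_\theta$ are
orthogonal, and their lengths depend only on $t$. By (\ref{small}) and
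(\ref{slow}), for large $t$, both $-e^tU_t$ and $-ie^tU_\theta/\mu$ are
within $C\eps(t)$ of the unit vector $(e^tW,0)$. So the restriction of
$\Theta$ to $\Sigma$, oriented by $(-U_t,U_\theta)$, is $\chi$ times the
area form, where
\begin{equation}\label{angle}
 1-C\eps(t)^2\le\chi
 =\frac{\langle-U_t,-iU_\theta\rangle}{|U_t||U_\theta|}\le1.
\end{equation}
For $z=e^{s+i\theta}$ with small $s>0$, define $t$ by
$s=\int_t^\infty|U_t|/|U_\theta|$, where the integrand is at most
$C/\mu$. Let $v(z)=U(t,\theta)$, and let $v(z)=0$ for $|z|\le1$. Then
$|v_s|=|v_\theta|$, and this tends to $0$ as $s\to0^+$ by
(\ref{derivs}). So $v$ is $\cc^1$ and weakly conformal on the closure of
a disk $D$ slightly larger than the unit disk, with
$v(\overline D)\subseteq X$.

\smallskip
\noindent\emph{A tubular neighborhood.}
$\Sigma$ is a graph $\{(F(\zeta),\zeta):\zeta\ne0\}$ with
$|F|=|\zeta|^{1/2}$. By (\ref{derivs}), $|D^lF|\le|\zeta|^{-l}$ for
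$l=0,1,2$ and small $\zeta$. It follows that for small $\zeta$,
$\zeta'$,
$$|F(\zeta')-F(\zeta)-DF(\zeta)(\zeta'-\zeta)|
\le C|\zeta|^{-2}|\zeta'-\zeta|^2:$$
use Taylor's formula if $|\zeta'-\zeta|\le|\zeta|/2$, and the bounds for
$l=0,1$ otherwise. So for $y,y'\in\Sigma$ near $0$,
\begin{equation}\label{reach}
 \dist(y'-y,T_y\Sigma)\le C|y|^{-4}|y'-y|^2.
\end{equation}
In particular, the second fundamental form of $\Sigma$, and hence the
gradient of $\chi$ along $\Sigma$, are bounded by $C|y|^{-4}$.

Let $\ell(w)=\dist(w,\Sigma)$ and $V=\{w\in X:\ell(w)<|w|^6\}$. If $y$,
$y'$ are both nearest points of $\Sigma$ to $w\in V$, then by
(\ref{reach}),
$$|y'-y|^2=2\langle w-y,y'-y\rangle\le C|w|^2|y'-y|^2,$$
so $y=y'$. The nearest point projection $\pi:V\to\Sigma$ is therefore
well-defined. It is smooth, with $D\pi=(\Id-S)^{-1}\Pi$, where $\Pi$ is
the orthogonal projection onto $T_{\pi(w)}\Sigma$ and $S$ is the shape
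operator for the normal vector $w-\pi(w)$. Thus
\begin{equation}\label{Dpi}
 \|D\pi-\Pi\|\le C\ell\,|w|^{-4}.
\end{equation}

Define $\Phi(w)=w$ on $X\setminus V$, and on $V$,
$$\Phi(w)=\pi(w)+\lambda(w)(w-\pi(w)),$$
where $\lambda=0$ for $\ell\le|w|^8$, $\lambda=1$ for $\ell\ge|w|^7$,
and
$$\lambda=\frac{1-|w|^8/\ell}{1-|w|}\quad\text{for }
|w|^8\le\ell\le|w|^7.$$
$\Phi$ is continuous, locally Lipschitz away from $0$, and fixes each
point of $\Sigma\cap X$. In the intermediate region, let
${\bf n}=\nabla\ell=(w-\pi(w))/\ell$. Then
$\ell\,\nabla\lambda=(1-\lambda){\bf n}+O(|w|)$, and by (\ref{Dpi}),
$$D\Phi=\lambda\,\Id+(1-\lambda)(\Pi+{\bf n}\otimes{\bf n})+O(|w|).$$
Here $\Pi+{\bf n}\otimes{\bf n}$ is an orthogonal projection. In the
other regions, $D\Phi$ is $\Id$ or $D\pi$. So $\Phi$ is Lipschitz on
$X$, and there is a constant $C_1$ such that its local Lipschitz
constant at each point $w$ is at most $(1+C_1|w|)^{1/2}$.

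\smallskip
\noindent\emph{The metric.}
Let $g$ be $\varrho$ times the Euclidean metric, where
$$\varrho(w)=\begin{cases}
\min\{1+C_1|w|,\ \chi(\pi(w))+2\ell(w)|w|^{-8}\}&\ell(w)<|w|^8,\\
1+C_1|w|&\text{otherwise.}\end{cases}$$
For $w\ne0$, the two formulas agree near the set $\ell=|w|^8$, and
$\varrho$ is locally Lipschitz with constant $C|w|^{-8}$. If $w\in V$
and $\pi(w)=U(t,\theta)$, then $e^{-t}$ is comparable to $|w|$, so
$\eps(t)^2\le K^2\sigma(|w|^{16})$. By (\ref{angle}) and (\ref{slow}),
$|\varrho(w)-1|\le C\sigma(|w|^{16})$ on $X$. Lemma \ref{lemmod},
applied to $\varrho-1$, shows that $g\in\cc^{0,\sigma}$.

\smallskip
\noindent\emph{Minimality.}
Let $f:D\to X$ be any $W^{1,2}$ map with the same trace as $v$. We
claim that almost everywhere,
\begin{equation}\label{calib}
 \Theta\big((\Phi\circ f)_x,(\Phi\circ f)_y\big)
 \le\varrho(f)\,|f_x\wedge f_y|\le\tfrac12\varrho(f)\,|\nabla f|^2.
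\end{equation}
The local Lipschitz bound for $\Phi$ gives
$|D(\Phi\circ f)\xi|^2\le(1+C_1|f|)|Df\,\xi|^2$ for all $\xi\in\re^2$,
almost everywhere. Together with Wirtinger's inequality
$\Theta(\xi,\xi')\le|\xi\wedge\xi'|$, this gives the first inequality in
(\ref{calib}) with the factor $1+C_1|f|$ in place of $\varrho(f)$. On
the open set $\{\ell<|w|^8\}$ we have $\Phi=\pi$. So where $f$ takes
values in this set, the inequality also holds with the factor
$$(\chi\circ\pi)\|D\pi\|^2\le\chi\circ\pi+C\ell|w|^{-4}
\le\chi\circ\pi+2\ell|w|^{-8},$$
evaluated at $w=f$. This proves (\ref{calib}).

For $f=v$, both inequalities in (\ref{calib}) are equalities, because
$\Phi\circ v=v$, $\varrho=\chi$ on $\Sigma\cap X$, and $v$ is weakly
conformal. Since $\Theta$ has constant coefficients, the integral over
$D$ of the LHS of (\ref{calib}) depends only on the trace of
$\Phi\circ f$, which is the trace of $v$. So $v$ minimizes both area and
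energy in $(X,g)$. It is non-constant and vanishes on the unit disk,
which completes the Proof of Theorem \ref{thmg}.
\end{example}

\end{document}
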